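\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\corr}{\mathrm{cor}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}


\begin{document}

\title{Orderings and rigidity of lattices\\ in products and in buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove rigidity theorems for groups of homeomorphisms of the line. If $\Gamma$ is a cocompact lattice in a product of compactly generated locally compact groups, then every action of $\Gamma$ on the line without global fixed points comes, up to semi-conjugacy, from a single factor and a homomorphism to $\R$. We deduce that the simple groups of Burger and Mozes are not left orderable.

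We also show that \.Zuk's spectral criterion for property (T), and its three-coloured version, force every action on the line to be trivial and every action on the circle to have finite image. This applies to every cocompact lattice of a thick irreducible Euclidean building of dimension at least two, including the exotic buildings.
\end{abstract}

\noindent{\bf MSC 2020 classification}: 20F60, 22E40, 37C85, 20E42.

\section{Introduction}

A countable group $\Gamma$ is left orderable exactly when it embeds in $Homeo_+(\R)$. Its space of left orders $\mathcal{LO}(\Gamma)$ is therefore governed by the space $Rep_\#(\Gamma,Homeo_+(\R))$ of its actions on the line without global fixed points, see \cite{GOD}. Both spaces can be very large. Alonso, Brum and Rivas \cite{ABR} showed that if $\Gamma$ is an amalgam of two non-abelian free groups along a cyclic subgroup, then every such action can be perturbed out of its semi-conjugacy class, and $\mathcal{LO}(\Gamma)$ is a Cantor set.

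At the other extreme are the amalgams of free groups along subgroups of finite index. These include the finitely presented torsion-free simple groups of Burger and Mozes \cite{BM}. They are lattices in products of trees, and in many respects they behave like lattices in Lie groups of higher rank. So do the lattices of Euclidean buildings, some of which are not linear \cite{BCL}. This work is about the following question.
$$\text{\em Which lattices of higher rank act on the line, and how?}$$

For the circle much is known. Ghys \cite{ghys} treated lattices in Lie groups, and bounded cohomology gives another approach \cite{BuMo}. Bader, Furman and Shaker \cite{BFS} treated lattices in products and groups of type $\widetilde A_2$. These theorems give no information about actions with a finite orbit, which is to say about actions on the line. For the line, Witte Morris \cite{witte} settled the arithmetic groups of higher $\mathbb Q$-rank, and Deroin and Hurtado \cite{DH} settled the irreducible lattices in real semisimple Lie groups of higher rank. Their proof relies on the structure theory of these groups. Our first result is a superrigidity theorem for arbitrary factors.

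\begin{thm}\label{teo product} {\em Let $G_1,\ldots,G_n$ be compactly generated, second countable, locally compact groups, and let $\Gamma$ be a cocompact lattice in $G_1\times\cdots\times G_n$. For every $\rho\in Rep_\#(\Gamma,Homeo_+(\R))$ there are an index $i$ and a homomorphism $\chi:\Gamma\to\R$ such that $\rho$ is semi-conjugated to an action which extends continuously to the closure of $\{(\gamma_i,\chi(\gamma)):\gamma\in\Gamma\}$ in $G_i\times\R$.

In particular, if $\Gamma$ has finite abelianization and projects densely to each factor, then $\rho$ is semi-conjugated to the restriction of a continuous action of one factor.}
\end{thm}

Here $\gamma_i$ is the $i$-th coordinate of $\gamma$. Compact groups act trivially on the line, so the theorem is most restrictive for totally disconnected factors.

\begin{cor}\label{cor BM} {\em Let $\Gamma$ be a cocompact lattice in $G_1\times G_2$, where $G_1$ and $G_2$ are as above, non-compact and totally disconnected. Suppose that $\Gamma$ has finite abelianization and that its infinite normal subgroups have finite index. Then every homomorphism $\Gamma\to Homeo_+(\R)$ is trivial. In particular, the simple groups of Burger and Mozes are not left orderable.}
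\end{cor}

We make three comments. First, $\chi$ cannot be omitted from Theorem \ref{teo product}, since a product of two free groups has actions by translations that involve both factors. Second, simplicity alone does not explain the corollary, because there are finitely presented simple left orderable groups \cite{HL}. Third, cocompactness is used throughout, and we do not treat non-uniform lattices.

Our second result needs no product structure. Let $X$ be a connected, locally finite, two-dimensional simplicial complex in which every simplex lies in a triangle. Suppose that $\Gamma$ acts on $X$ properly and cocompactly, preserving some positive weights on the triangles (for instance constant weights). The link of a vertex $v$ is then a weighted graph. We denote by $\lambda(v)$ the second largest eigenvalue of the random walk on it.

\begin{thm}\label{teo spectral} {\em Assume one of the following conditions.
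\begin{enumerate}
\item[(a)] $\lambda(v)<1/2$ for every vertex $v$.
\item[(b)] The vertices have a $\Gamma$-invariant colouring by $1,2,3$ in which each triangle receives all three colours, and $\lambda(v)\le\lambda_i$ for the vertices of colour $i$, where $\lambda_i\in[0,1]$ and
$$\arccos\lambda_1+\arccos\lambda_2+\arccos\lambda_3>\pi.$$
\end{enumerate}
Then every homomorphism $\Gamma\to Homeo_+(\R)$ is trivial, and every homomorphism $\Gamma\to Homeo_+(S^1)$ has finite image.}
\end{thm}

These are the standard criteria for property (T) that descend from Garland's work \cite{garland}. For (a) see \cite{BS,zuk}, and for (b) see \cite{DJ,EJ,kassabov}. Navas \cite{navas T} proved that Kazhdan groups act on the circle through finite groups if the action is of class $C^{1+\alpha}$ with $\alpha>1/2$, and he asked about actions by homeomorphisms \cite[Questions 2 and 3]{navas ICM}. Theorem \ref{teo spectral} settles this for the groups covered by the two criteria. (Random groups had been shown not to be left orderable by a different method \cite{orlef}.) The constants cannot be improved, as one sees from $\Z^2$ acting on the triangulated plane. They are good enough to reach every thick Euclidean building.

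\begin{thm}\label{teo building} {\em Let $\Gamma$ act properly and cocompactly on a locally finite thick Euclidean building of irreducible type and dimension at least two. Then every homomorphism $\Gamma\to Homeo_+(\R)$ is trivial, and every homomorphism $\Gamma\to Homeo_+(S^1)$ has finite image. In particular, $\Gamma$ is not left orderable.}
\end{thm}

The proofs use the harmonic coordinates of Deroin, Kleptsyn, Navas and Parwani \cite{DKNP}, which are also the starting point of \cite{DH}; see \cite{BGM} for a recent account. In these coordinates an action on the line resembles a harmonic cocycle in a Hilbert space, and we follow the Hilbert space arguments of Shalom \cite{shalom} for products and of Garland and Pansu \cite{garland,pansu} for complexes. The difficulty is that the group preserves no measure on the line, so there is no invariant norm. For products we replace the norm by a Liouville theorem. For complexes, each corner of a triangle has to be integrated against a different measure. The main new observation is that Garland's identity survives this, because its three terms are the partial derivatives of one cubic polynomial (Lemma \ref{lem cubic}).

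After the preliminaries of \S\ref{sec prelim}, we state three main lemmas in \S\ref{sec reduction} and derive the results above from them. The lemmas are proved in \S\ref{sec coordinates} and \S\ref{sec last}.

\begin{rem} We understand from Witte Morris's exposition of \cite{DH} that its method adapts to $p$-adic algebraic groups. For lattices in real or $p$-adic algebraic groups we claim only a new proof. We know of no earlier general result on the line for lattices in products of trees or in exotic buildings.
\end{rem}

\section{Preliminaries}\label{sec prelim}

\subsection{Semi-conjugacy}

All actions on the line preserve orientation, and we write $\gamma t$ for $\rho(\gamma)(t)$. We identify open intervals with $\R$ when convenient. As in \cite{ABR}, two actions are {\em semi-conjugated} if there is an equivariant non-decreasing map between them whose image is unbounded in both directions. This is an equivalence relation, and it preserves the absence of global fixed points.

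We use three standard facts \cite{GOD}.
\begin{itemize}
\item A non-trivial action restricts to an action without global fixed points on some open interval.
\item If a finitely generated group acts without global fixed points, then all orbits are unbounded in both directions, and the interior of some compact interval meets every orbit.
\item If an action without global fixed points preserves a non-zero Radon measure, then it is semi-conjugated to an action by translations.
\end{itemize}

\subsection{Walks and harmonic functions}\label{sec walks}

The following setting covers both lattices and groups acting on complexes.

\begin{defi} Let a finitely generated group $\Gamma$ act properly discontinuously and cocompactly on a second countable locally compact space $X$, preserving a Radon measure $m$ of full support. A {\em $\Gamma$-walk} is a continuous, symmetric, $\Gamma$-invariant function $p:X\times X\to[0,\infty)$ such that
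\begin{itemize}
\item $p(x,x)>0$ and $\int p(x,y)\,dm(y)=1$ for every $x$,
\item the support of $p$ is compact modulo $\Gamma$,
\item any two points are joined by a finite chain on whose consecutive points $p$ is positive.
\end{itemize}
\end{defi}

We write $Ph(x)=\int h(y)p(x,y)\,dm(y)$, and $p^N$ for the kernel of $P^N$. A locally bounded Borel function $h$ is {\em harmonic} where $Ph=h$. A locally bounded family of harmonic functions is equicontinuous. By the maximum principle, a $\Gamma$-invariant harmonic function is constant.

The open sets $\{p^N>0\}$ increase with $N$ and exhaust $X\times X$. Hence for every compact $K\subset X$ there are $N$ and $C$ such that
\begin{equation}\label{eq kernel}
p(y,\cdot)\le C\,p^N(x,\cdot)\qquad\text{for all }x,y\in K.
\end{equation}
This gives {\em Harnack's inequality}: there is a compact set $K'\supset K$ such that every $h$ which is non-negative and harmonic on $K'$ satisfies $\sup_K h\le C\inf_K h$.

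Fix a continuous, compactly supported function $\psi\geq0$ with $\sum_\gamma\psi(\gamma^{-1}x)=1$ for all $x$. A {\em random $N$-step} is a pair $(x,y)$ whose law is proportional to $\psi(x)p^N(x,y)\,dm(x)\,dm(y)$. Since $p^N$ is symmetric and invariant, a $\Gamma$-invariant function of a random $N$-step has the same law at $(x,y)$ and at $(y,x)$.

\subsection{Symmetric random homeomorphisms}

The next identity comes from \cite{DKNP}.

\begin{lem}\label{lem area} {\em Let $T$ be a random increasing homeomorphism of an open interval $J$. Assume that $T$ and $T^{-1}$ have the same law, that $T$ is always $C$-bi-Lipschitz, and that $T(s)$ is a bounded random variable for each $s$. Let $A(s)$ be the expected area of $\{(a,b)\in J^2: a<s<b<T(a)\}$. Then
\begin{align}
A(s_2)-A(s_1)&=\int_{s_1}^{s_2}\E\,(T(s)-s)\,ds,\label{eq area}\\
\frac1{2C}\,\E\,(T(s)-s)_+^2\le A(s)&\le C\,\E\,(T(s)-s)_+^2.\label{eq area bounds}
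\end{align}}
\end{lem}

\noindent{\bf Proof:} Let $s_1<s_2$. For almost every pair $a<b$ we have
$$1_{a<s_2<b}-1_{a<s_1<b}=1_{s_1<a<s_2}-1_{s_1<b<s_2}.$$
Integrating over $\{a<b<T(a)\}$ gives the integral of $(T(s)-s)_+-(s-T^{-1}(s))_+$ over $[s_1,s_2]$. Taking expectations and replacing $T^{-1}$ by $T$ yields \eqref{eq area}.

The region defining $A(s)$ is empty unless $\delta=T(s)-s$ is positive. In that case it lies in a rectangle with sides $\delta$ and $C\delta$, and it contains a right triangle with legs $\delta$ and $\delta/C$. This gives \eqref{eq area bounds}. \hfill$\square$

\subsection{Links and correlations}\label{sec links}

For random variables $Y,Z$ with finitely many values, $\corr(Y,Z)$ denotes the least $\lambda\geq 0$ such that $\E f(Y)g(Z)\le\lambda\|f(Y)\|_2\|g(Z)\|_2$ whenever $f(Y)$ and $g(Z)$ have mean zero.

Let $X$ be a weighted complex as in Theorem \ref{teo spectral}. We write $w(\sigma)$ for the weight of a triangle. For a vertex or an edge, $w$ is the total weight of the triangles containing it. We denote by $\E_v$ the average over the triangles $\{v,y,z\}$ containing $v$, with probabilities proportional to $w$. In the coloured case we order $y,z$ by colour. The link is then bipartite, and
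$$\corr(y,z)=\max\{\lambda(v),0\}.$$

On the vertices, put $m(v)=w(v)$, $p(v,v)=1/(2w(v))$, and $p(v,y)=w(vy)/(4w(v)w(y))$ for neighbours $v,y$. This is a $\Gamma$-walk. A function $h$ is harmonic at $v$ exactly when $\E_v[h(y)+h(z)]=2h(v)$.

\section{Reduction to main lemmas}\label{sec reduction}

The first lemma attaches a coordinate on the line to each point of $X$. For $X=\Gamma$ it is contained in \cite{DKNP}. We need it for other spaces, so we prove it in full in \S\ref{sec coordinates}.

\begin{lem}\label{lem coordinates} {\bf (Harmonic coordinates):} {\em Let $p$ be a $\Gamma$-walk on $X$ and let $\rho\in Rep_\#(\Gamma,Homeo_+(\R))$. After replacing $\rho$ by a semi-conjugated action, there is a continuous function $F:X\times\R\to\R$ with the following properties.
\begin{enumerate}
\item $F(\gamma x,\gamma t)=F(x,t)$, and each $F_x=F(x,\cdot)$ is an increasing homeomorphism of $\R$.
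\item Each $F(\cdot,t)$ is harmonic.
\item For every compact $K\subset X$ there is $C$ such that, for $x,y\in K$, the map $T_{xy}=F_y\circ F_x^{-1}$ is $C$-bi-Lipschitz and moves no point by more than $C$.
\item There is $\varepsilon>0$ such that a random $1$-step $(x,y)$ satisfies $\E\,(T_{xy}(s)-s)^2\ge\varepsilon$ for every $s\in\R$.
\end{enumerate}}
\end{lem}

Note that $T_{\gamma x,\gamma y}=T_{xy}$. For the second lemma, $X=G$ is a locally compact group and $\Gamma$ is a cocompact lattice acting on the left. Given a probability measure $\mu$ on $G$, we write $P_\mu u(x,t)=\int u(xg,t)\,d\mu(g)$.

\begin{lem}\label{lem liouville} {\bf (Liouville property):} {\em Let $F:G\times\R\to\R$ be continuous and satisfy properties 1 and 3 above. Let $\mu$ be symmetric and compactly supported, and suppose that $P_\mu F=F+c$ for a constant $c$. Then $c=0$. Moreover, every bounded, continuous, $\Gamma$-invariant function $u$ on $G\times\R$ with $P_\mu u=u$ satisfies $u(xg,t)=u(x,t)$ for all $g$ in the support of $\mu$.}
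\end{lem}

The third lemma concerns finite buildings only. For background on buildings see \cite{AB}.

\begin{lem}\label{lem spherical} {\em Consider a finite thick spherical building of rank at least two, possibly reducible. Let $Y_j$ be the vertex of type $j$ of a uniformly random chamber. For $j\ne k$, let $d_{jk}$ be the spherical distance between the vertices of types $j$ and $k$ of a chamber. Then $d_{jk}\le\pi/2$ and
$$\corr(Y_j,Y_k)\le\cos d_{jk},$$
with strict inequality if $d_{jk}<\pi/2$.}
\end{lem}

\noindent{\bf How the results are derived:} Theorem \ref{teo product} and its corollary follow from Lemmas \ref{lem coordinates} and \ref{lem liouville}. Theorem \ref{teo spectral} follows from Lemma \ref{lem coordinates} and the identity in Lemma \ref{lem cubic}. Theorem \ref{teo building} follows from Theorem \ref{teo spectral} and Lemma \ref{lem spherical}.

\subsection{Superrigidity in products}

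Here we prove Theorem \ref{teo product}. Let $G=G_1\times\cdots\times G_n$, with identity $e$. Since $G$ contains a cocompact lattice, $G$ and its factors are unimodular, and $\Gamma$ is finitely generated.

Choose on each $G_i$ a symmetric probability measure $\mu_i$ with a continuous, compactly supported density that is positive on a compact generating neighbourhood of the identity. Put $P_i=P_{\mu_i}$. These operators commute, and $P=P_1\cdots P_n$ is the operator of a $\Gamma$-walk on $G$.

Let $F$ be given by Lemma \ref{lem coordinates}, and let $\nu_x=dF_x$ be the Stieltjes measure of $F_x$. Then $\gamma_*\nu_x=\nu_{\gamma x}$. By property 3 and cocompactness, $F(xg,t)-F(x,t)$ is bounded as long as $g$ stays in a compact set.

If $\Gamma$ preserves a non-zero Radon measure on the line, the action is semi-conjugated to the action by translations of some homomorphism $\chi$, and the theorem holds. From now on we assume that there is no such measure.

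\medskip
\noindent{\bf Step 1: $F$ is harmonic for each factor.} The function $P_iF-F$ is bounded, continuous, $\Gamma$-invariant and fixed by $P$. By Lemma \ref{lem liouville} it does not depend on $x$. It is therefore a $\Gamma$-invariant function of $t$, and it is a difference of two increasing functions. The total variation of its Stieltjes measure is an invariant Radon measure, so it vanishes. Thus $P_iF-F$ is constant, and Lemma \ref{lem liouville} gives $P_iF=F$.

\medskip
\noindent{\bf Step 2: $F$ splits as a sum.} Let $g\in G_j$ and $u(x,t)=F(xg,t)-F(x,t)$. For $i\ne j$, the element $g$ commutes with $G_i$, so $P_iu=u$. By Lemma \ref{lem liouville}, $u$ is invariant under right translation by $G_i$. Hence $u$ depends only on $x_j$ and $t$. It follows that
\begin{equation}\label{eq split}
F(x,t)=F(e,t)+\sum_j a_j(x_j,t),\qquad a_j(x_j,t)=F(x_j,t)-F(e,t).
\end{equation}

\noindent{\bf Step 3: isolating one factor.} The measure $\nu_x$ depends on $x$, since otherwise it would be invariant. So there is $i$ such that $\nu_{xg}\neq\nu_x$ for some $x\in G$ and $g\in G_i$. Define
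$$\alpha_x=\nu_x-\inf_{g\in G_i}\nu_{xg}=\sup_{g\in G_i}(\nu_x-\nu_{xg}),$$
where the infimum and supremum are taken in the lattice of measures. The measures $\alpha_x$ are non-negative, have no atoms, and are not all zero. They satisfy $\gamma_*\alpha_x=\alpha_{\gamma x}$. By \eqref{eq split}, $\alpha_x$ depends only on $x_i$, and $\alpha_x-\alpha_e=da_i(x_i,\cdot)$. Put
$$F'(x,t)=a_i(x_i,t)+\int_0^t d\alpha_e .$$
This function is continuous, it depends only on $(x_i,t)$, and it is harmonic in $x$ by Step 1. Its increments are
\begin{align*}
F'(x,t')-F'(x,t)&=\alpha_x([t,t'])&&\text{for }t<t',\\
F'(xg,t)-F'(x,t)&=F(xg_i,t)-F(x,t)&&\text{for }g\in G.
\end{align*}
Both right-hand sides are $\Gamma$-invariant. Hence $F'(\gamma x,\gamma t)-F'(x,t)$ is a constant $\chi(\gamma)$, and $\chi:\Gamma\to\R$ is a homomorphism.

\medskip
\noindent{\bf Step 4: extending the action.} The function $x\mapsto\alpha_x([t,t'])$ is harmonic and non-negative. By Harnack's inequality, all the $\alpha_x$ have the same support. This support is non-empty and $\Gamma$-invariant, so it is unbounded in both directions. Therefore $c(t)=F'(e,t)$ maps $\R$ onto an open interval $J$. For $g\in G_i$, the formula $S_g(c(t))=F'(g,t)$ defines a strictly increasing continuous map $S_g:J\to\R$. It is jointly continuous in $g$ and the point of $J$. We have
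$$c(\gamma t)=F'(\gamma^{-1},t)+\chi(\gamma)=S_{\gamma_i^{-1}}(c(t))+\chi(\gamma).$$
So $c$ semi-conjugates our action to the action on $J$ in which $\gamma$ acts by $s\mapsto S_{\gamma_i^{-1}}(s)+\chi(\gamma)$.

Let $H$ be the closure of the image of $\Gamma$ in $G_i\times\R$. For $(g,r)\in H$, the map $s\mapsto S_{g^{-1}}(s)+r$ is strictly increasing and takes values in the closure of $J$. Since $J$ is open, it takes values in $J$. By density and joint continuity, these maps obey the group law of $H$. They form the required continuous action. \hfill$\square$

\medskip
\noindent{\bf Proof of Corollary \ref{cor BM}:} If there is a non-trivial action, there is one without global fixed points. Apply Theorem \ref{teo product} to it. We have $\chi=0$, and we may assume that $i=1$. We obtain a continuous action, without global fixed points, of the closure $H$ of the projection of $\Gamma$ to $G_1$.

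Let $U$ be a compact open subgroup of $G_1$. Every orbit of $U\cap H$ is compact, and its largest point is fixed. Hence $U\cap H$ acts trivially, and so does $\Gamma\cap(U\times G_2)$. This last group is cocompact in the open non-compact subgroup $U\times G_2$, so it is infinite. The kernel of the action of $\Gamma$ then has finite index. A finite group acts trivially on the line, and we have a contradiction.

The groups of \cite{BM} are infinite simple cocompact lattices in a product of automorphism groups of two regular trees, so they satisfy the hypotheses. \hfill$\square$

\subsection{Garland's identity on the line}\label{sec garland}

Here we prove the first assertion of Theorem \ref{teo spectral}. In what follows $\{i,j,k\}=\{1,2,3\}$.

\begin{lem}\label{lem cubic} {\em Let $\kappa_{ij}$ be real numbers with $\kappa_{ij}+\kappa_{ji}=1$. On $\R^3$ define
$$Q_i=\kappa_{ij}(r_j-r_i)^2+\kappa_{ik}(r_k-r_i)^2-2(r_j-r_i)(r_k-r_i).$$
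Then there is a cubic polynomial $\Phi$, depending only on the differences $r_j-r_i$, such that
$$d\Phi=Q_1\,dr_1+Q_2\,dr_2+Q_3\,dr_3 .$$}
\end{lem}

\noindent{\bf Proof:} The form on the right is closed, because
$$\frac{\partial Q_i}{\partial r_j}-\frac{\partial Q_j}{\partial r_i}=2(\kappa_{ij}+\kappa_{ji})(r_j-r_i)-2(r_k-r_i)+2(r_k-r_j)=0.$$
So it has a homogeneous cubic primitive $\Phi$. Expanding shows that $Q_1+Q_2+Q_3=0$. Hence $\Phi$ is constant in the direction $(1,1,1)$. \hfill$\square$

\medskip
We now choose the coefficients. In case (a), take all $\kappa_{ij}=1/2$ and number the vertices of each triangle arbitrarily. In case (b), number them by colour. Choose angles $0<\theta_i<\arccos\lambda_i$ with sum $\pi$, and put
$$\kappa_{ij}=\frac{\cos\theta_i\sin\theta_j}{\sin\theta_k}.$$
Then $\kappa_{ij}>0$, $\kappa_{ij}+\kappa_{ji}=1$ and $\kappa_{ij}\kappa_{ik}=\cos^2\theta_i>\lambda_i^2$.

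A {\em corner} is a triangle $\{v,y,z\}$ with a chosen vertex $v$. If $v,y,z$ have numbers $i,j,k$, the corner carries the quadratic form
$$Q(a,b)=\kappa_{ij}a^2+\kappa_{ik}b^2-2ab,$$
where $a$ is attached to $y$ and $b$ to $z$.

We claim that there is $\delta>0$ with the following property. If $u$ is a function on the link of a vertex $v$, and $a=u(y)$ and $b=u(z)$ satisfy $\E_v[a+b]=0$, then
\begin{equation}\label{eq link}
\E_v\,Q(a,b)\ \ge\ \delta\;\E_v[a^2+b^2].
\end{equation}
In case (a) we have $2\E_v[ab]\le\lambda(v)\,\E_v[a^2+b^2]$, so the constant $\frac12-\lambda(v)$ works at $v$. In case (b) the means of $a$ and $b$ are opposite, so $\E_v[ab]$ is at most their covariance. Therefore
$$2\E_v[ab]\le2\lambda_i\sqrt{\E_v[a^2]\,\E_v[b^2]}\le\frac{\lambda_i}{\cos\theta_i}\,\E_v[\kappa_{ij}a^2+\kappa_{ik}b^2].$$
There are finitely many orbits of vertices, so \eqref{eq link} follows in both cases.

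A $\Gamma$-invariant function $\varphi$ on corners can be summed over triangles or over vertices:
\begin{equation}\label{eq count}
\sum_{\sigma\bmod\Gamma}\frac{w(\sigma)}{|\Gamma_\sigma|}\sum_{v\in\sigma}\varphi(v,\sigma)=\sum_{v\bmod\Gamma}\frac{w(v)}{|\Gamma_v|}\,\E_v\,\varphi .
\end{equation}
Here $\Gamma_\sigma$ and $\Gamma_v$ are the stabilizers.

Suppose that $\Gamma$ acts on the line without global fixed points. Let $F$ be given by Lemma \ref{lem coordinates} for the walk of \S\ref{sec links}. For $L>0$ and a corner $(v,\sigma)$ with $\sigma=\{v,y,z\}$, put
$$\varphi_L(v,\sigma)=\int_{-L}^{L}Q\big(T_{vy}(s)-s,\;T_{vz}(s)-s\big)\,ds .$$
This is a $\Gamma$-invariant function on corners. We estimate the two sides of \eqref{eq count} as $L\to\infty$.

Fix a triangle $\sigma=\{x_1,x_2,x_3\}$ and consider the curve $r_i(t)=F(x_i,t)$ in $\R^3$. Then $\varphi_L(x_i,\sigma)$ is the integral of $Q_i\,dr_i$ over the arc where $|r_i|\le L$. By property 3, the differences $r_j-r_i$ are bounded along the curve. Hence $Q_i$ and $\Phi$ are bounded along it, and replacing the arc $|r_i|\le L$ by the arc $|r_1|\le L$ changes the integral by a bounded amount. By Lemma \ref{lem cubic},
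$$\sum_i\varphi_L(x_i,\sigma)=\int_{|r_1|\le L}d\Phi+O(1)=O(1).$$
So the left side of \eqref{eq count} is bounded.

On the other hand, harmonicity allows us to apply \eqref{eq link} to $u(y)=T_{vy}(s)-s$, for every $v$ and $s$. By property 4, the right side of \eqref{eq count} is at least a positive constant times $L$. This is a contradiction.

Thus $\Gamma$ has no action without global fixed points, and so every action of $\Gamma$ on the line is trivial. \hfill$\square$

\subsection{Actions on the circle}

Here we finish the proof of Theorem \ref{teo spectral}. Let $\Gamma$ act on $S^1$. Subgroups of finite index satisfy the same hypothesis as $\Gamma$, so by \S\ref{sec garland} it suffices to find a finite orbit.

In fact it suffices to find an invariant probability measure. In that case the rotation number is a homomorphism to $\R/\Z$, and its kernel fixes the support of the measure pointwise. This kernel has finite index, because $\Gamma$ is finitely generated and has no non-trivial action by translations of the line.

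The equivariant maps $v\mapsto\nu_v$ from vertices to probability measures on $S^1$ form a non-empty compact convex set, on which $P$ acts continuously. Take a fixed point. If some $\nu_v$ has an atom, choose $v$ and $t$ for which $\nu_v(\{t\})$ is maximal. By the maximum principle, $\nu_x(\{t\})$ does not depend on $x$. Then all points in the orbit of $t$ have the same positive $\nu_v$-mass, and this orbit is finite. So we may assume that there are no atoms.

For neighbours $v,y$, let $D_{vy}$ be the continuous function on $S^1$ determined by
$$dD_{vy}=\nu_y-\nu_v,\qquad\int D_{vy}\,d\nu_v=0.$$
Since $\int D_{vy}\,dD_{vy}=0$, this function also has mean zero for $\nu_y$. Hence $D_{yv}=-D_{vy}$. By harmonicity $\E_v[D_{vy}+D_{vz}]$ is constant on the circle, and it has mean zero, so it vanishes. Put
$$\varphi(v,\sigma)=\int Q(D_{vy},D_{vz})\,d\nu_v .$$

For a triangle $\sigma=\{x_1,x_2,x_3\}$, the sum $D_{x_1x_2}+D_{x_2x_3}+D_{x_3x_1}$ is a constant, say $3c$. On the universal cover of the circle we can therefore choose primitives $r_i$ of $\nu_{x_i}$ such that, with indices modulo $3$,
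$$r_{i+1}-r_i=D_{x_ix_{i+1}}-c,\qquad r_{i-1}-r_i=D_{x_ix_{i-1}}+c .$$
The differences are periodic, so the integral of $d\Phi$ over one period is zero. The terms linear in $c$ integrate to zero, and we get
$$0=\sum_i\int Q_i\,dr_i=\sum_i\Big(\varphi(x_i,\sigma)+(\kappa_{ij}+\kappa_{ik}+2)\,c^2\Big).$$
Thus the left side of \eqref{eq count} is at most zero. By \eqref{eq link}, each $D_{vy}$ vanishes on the support of $\nu_v$.

Harmonicity shows that the support of $\nu_y$ is contained in that of $\nu_v$. So $D_{vy}$ is locally constant off the support of $\nu_v$, and it vanishes identically. Hence $\nu_v$ does not depend on $v$, and it is an invariant measure. \hfill$\square$

\subsection{Euclidean buildings}

Here we prove Theorem \ref{teo building}. The conclusions pass from a subgroup of finite index to the whole group, so we may assume that $\Gamma$ preserves types.

Choose three types and call them $1,2,3$. Let $X$ be the complex of simplices whose vertices have these types. It is connected, because any two chambers are joined by a gallery. Give each triangle a weight equal to the number of chambers containing it. These triangles are congruent Euclidean triangles. Let $\beta_i$ be the angle at the vertex of type $i$, so that $\beta_1+\beta_2+\beta_3=\pi$.

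The link in the building of a vertex $v$ of type $i$ is a finite thick spherical building, in which $d_{jk}=\beta_i$. The pair $(y,z)$ of \S\ref{sec links} is the pair of vertices of types $j,k$ of a uniformly random chamber of this link. Let $\lambda_i$ be the maximum of $\corr(y,z)$ over the finitely many orbits of vertices of type $i$. By Lemma \ref{lem spherical}, $\arccos\lambda_i\ge\beta_i$, with strict inequality if $\beta_i<\pi/2$. A triangle has at least two acute angles, so condition (b) of Theorem \ref{teo spectral} holds. \hfill$\square$

\section{Proof of Lemma \ref{lem coordinates}}\label{sec coordinates}

Fix $o\in X$ and a compact interval $I=[t_0,t_1]$ whose interior meets every orbit. We first construct a harmonic function that is only monotone in $t$. We then modify the line so that it gives coordinates, and finally we prove the estimates.

\medskip
\noindent{\bf Step 1: approximate solutions.} The function $H(x,t)=\sum_\gamma\psi(\gamma^{-1}x)\,\gamma^{-1}t$ is continuous and $\Gamma$-invariant, and each $H(x,\cdot)$ is an increasing homeomorphism of $\R$. Let $\omega:\R\to[0,\frac12]$ be continuous and non-decreasing, equal to $0$ on $(-\infty,0]$ and to $\frac12$ on $[1,\infty)$. For $n\geq1$, put $\omega_n^{\pm}=\omega(\pm H-n)$ and consider the equation
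\begin{equation}\label{eq approx}
u=(1-\omega_n^+-\omega_n^-)\,Pu+\omega_n^+ ,
\end{equation}
where $P$ acts on the variable $x$.

For $q\in[0,1]$, the expression $q+\omega_n^+(1-q)-\omega_n^-q$ lies in $[0,1]$. It is non-decreasing in $t$, and has slope at least $\frac12$ in $q$. Iterating the right side of \eqref{eq approx} from $u=0$ therefore gives an increasing sequence. Its limit is a solution $u_n:X\times\R\to[0,1]$ that is $\Gamma$-invariant, non-decreasing in $t$ and continuous in $x$. On any given compact subset of $X\times\R$, it is harmonic in $x$ once $n$ is large.

Let $d_n(x)=u_n(x,t_1)-u_n(x,t_0)$ and $c_n=d_n(o)$. The bound on the slope gives $d_n\ge\frac12Pd_n$. If $c_n=0$, it follows that $d_n$ vanishes everywhere. By invariance, $u_n(x,\cdot)$ is then constant on every translate of $I$, so $u_n$ does not depend on $t$. Letting $t\to\pm\infty$ in \eqref{eq approx} gives $u_n=\frac12Pu_n+\frac12=\frac12Pu_n$, which is absurd. Hence $c_n>0$.

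\medskip
\noindent{\bf Step 2: passing to the limit.} We claim that the functions $(u_n-u_n(o,t_0))/c_n$ are bounded on each compact set, uniformly for $n$ large. The constants below may depend on the compact sets involved, but not on $n$.

Harnack's inequality gives $d_n\le Cc_n$ on compact subsets of $X$. Any compact interval is covered by finitely many translates of $I$. By invariance, for $x,t,t'$ in compact sets and $n$ large,
\begin{equation}\label{eq vertical}
|u_n(x,t)-u_n(x,t')|\le Cc_n .
\end{equation}

To control the variation in $x$, take a compact set $K\ni o$ with $\Gamma K=X$, and let $K'$ be as in Harnack's inequality. Let $M_n$ be the maximum of $u_n(\cdot,t_0)$ on $K$. Finitely many translates of $K$ cover $K'$, so invariance and \eqref{eq vertical} give $u_n(\cdot,t_0)\le M_n+Cc_n$ on $K'$. The function $M_n+Cc_n-u_n(\cdot,t_0)$ is thus non-negative and harmonic on $K'$, and it takes the value $Cc_n$ at some point of $K$. Hence it is at most $C'c_n$ on $K$. Since $K$ can be arbitrarily large, the claim follows.

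Let $D$ be a countable, dense, $\Gamma$-invariant subset of $\R$ containing $t_0$ and $t_1$. By equicontinuity, a subsequence of the normalized functions converges for each $t\in D$, locally uniformly in $x$. The limit $f:X\times D\to\R$ is $\Gamma$-invariant, harmonic in $x$ and non-decreasing in $t$. It satisfies $f(o,t_1)-f(o,t_0)=1$.

\medskip
\noindent{\bf Step 3: a new line.} For $t\in\R$, the one-sided limits $f(\cdot,t^\pm)$ along $D$ are harmonic. Let
$$\mathcal L=\big\{(1-\tau)f(\cdot,t^-)+\tau f(\cdot,t^+):\ t\in\R,\ \tau\in[0,1]\big\}.$$
This is a totally ordered set of harmonic functions. The group $\Gamma$ acts on it by $(\gamma h)(x)=h(\gamma^{-1}x)$, preserving the order. By Harnack's inequality, two distinct elements of $\mathcal L$ differ at every point. So evaluation at $x$ is an order isomorphism from $\mathcal L$ onto an interval $J_x$.

Harnack's inequality also gives $f(o,\gamma t_1)>f(o,\gamma t_0)$ for all $\gamma$. There are translates of $I$ arbitrarily far in both directions, so $J_x$ is open. Each endpoint of $J_x$, as a function of $x$, is either always infinite or an invariant harmonic function. Thus $J_x=J$ does not depend on $x$.

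It follows that $\mathcal L$ is a line, and $t\mapsto f(\cdot,t^+)$ is a semi-conjugacy from $\rho$ to the action on $\mathcal L$. We replace $\rho$ by this action and put $F(x,h)=h(x)$. This function is continuous in each variable and monotone in the second, so it is continuous. Properties 1 and 2 hold, except that so far $F_x$ is only known to be a homeomorphism onto $J$. Harnack's inequality for differences of elements of $\mathcal L$ shows that the maps $T_{xy}:J\to J$ are uniformly bi-Lipschitz for $x,y$ in a compact set.

\medskip
\noindent{\bf Step 4: the estimates.} Let $(x,y)$ be a random $N$-step and $T=T_{xy}$. Then $T$ and $T^{-1}$ have the same law, and $\E\,T(s)=s$ by harmonicity. By Lemma \ref{lem area}, $A(s)$ is a constant $A_N$.

If $A_N=0$, then $T(s)\le s$ almost surely for each $s$, and by symmetry $T$ is the identity. Then $F$ does not depend on $x$, so the action is trivial, which is false. Hence $A_N>0$. The upper bound in \eqref{eq area bounds}, with $N=1$, gives property 4 on $J$.

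If $J$ had a finite endpoint $s_0$, the Lipschitz bound would give $|T(s)-s|\le(C+1)|s-s_0|$. Then $A(s)$ would tend to zero as $s\to s_0$. Hence $J=\R$.

It remains to bound the displacement. Let $K$ be a compact set containing the support of $\psi$, and take $N$ as in \eqref{eq kernel}. By the lower bound in \eqref{eq area bounds}, the quantity $\E|T(s)-s|=2\,\E(T(s)-s)_+$ is bounded by a constant $C_1$ independent of $s$. So for each $s$ there is $x\in K$ such that the point $t_s=F_x^{-1}(s)$ satisfies
$$\int|F(z,t_s)-s|\,p^N(x,z)\,dm(z)\le C_1 .$$
By harmonicity and \eqref{eq kernel}, there is $R$ independent of $s$ such that $|F(y,t_s)-s|\le R$ for all $y\in K$.

Now take any point $t$ of the line and any $x\in K$, and put $s=F(x,t)$. Then $t$ lies between $t_{s-R-1}$ and $t_{s+R+1}$. Hence $|F(y,t)-s|\le2R+1$ for all $y\in K$. This completes property 3. \hfill$\square$

\section{On recurrence and finite buildings}\label{sec last}

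In this section we prove the two remaining lemmas. They are independent of each other.

\subsection{Proof of Lemma \ref{lem liouville}}

Choose $x\in\Gamma\backslash G$ according to the invariant probability measure, and choose $g$ independently according to $\mu$. The random homeomorphism $T=T_{x,xg}$ has the same law as its inverse. It is uniformly bi-Lipschitz and moves points by at most some constant $R$. By Lemma \ref{lem area}, the function $A$ is bounded and satisfies $A(s_2)-A(s_1)=c\,(s_2-s_1)$. Hence $c=0$.

Let $Z=\Gamma\backslash(G\times\R)$ and $\nu_x=dF_x$. Define a measure $\xi$ of full support on $Z$ by
$$\int h\,d\xi=\int_{\Gamma\backslash G}\int_\R h(x,t)\,d\nu_x(t)\,dx .$$
The image of $\xi$ under $F$ is Lebesgue measure. Since $\nu_x=\int\nu_{xg}\,d\mu(g)$ and $\mu$ is symmetric, we have $\int P_\mu h\,d\xi=\int h\,d\xi$.

For a function $h$ on $Z$, write $h'(x,t,g)=h(xg,t)$. Let $\langle\cdot\rangle$ denote integration against $\xi\otimes\mu$, so that $\langle h'\rangle=\langle h\rangle$. We may assume that $|u|\le1$. Put
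$$V=P_\mu(u^2)-u^2=\int(u'-u)^2\,d\mu,\qquad\eta=\big(1-|F|/L\big)_+ .$$
Then
$$\int\eta V\,d\xi=\langle(\eta-\eta')\,u'^2\rangle=\int(\eta-P_\mu\eta)\,u^2\,d\xi+\langle(\eta-\eta')(u'^2-u^2)\rangle .$$
We have $|\eta-\eta'|\le R/L$, and $\eta=\eta'$ when $|F|>L+R$. Because $P_\mu F=F$, the function $\eta-P_\mu\eta$ vanishes unless $F$ is within $R$ of $0$, $L$ or $-L$. So the first term on the right is at most $6R^2/L$.

The second term is at most $(R/L)(2L+2R)$, which stays bounded as $L\to\infty$. By monotone convergence, $\int V\,d\xi$ is finite. The Cauchy--Schwarz inequality now gives the better bound
$$\frac{2R}{L}\,(2L+2R)^{1/2}\Big(\int V\,d\xi\Big)^{1/2}$$
for the second term, and this tends to zero. Hence $\int V\,d\xi=0$. Since $u$ is continuous and $\xi$ has full support, $u(xg,t)=u(x,t)$ for every $g$ in the support of $\mu$. \hfill$\square$

\subsection{Proof of Lemma \ref{lem spherical}}

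We use induction on the rank. The inductive step is a form of Kassabov's inequality for angles between subspaces \cite{kassabov}. It has been used for buildings in a similar way by Oppenheim \cite{oppenheim}.

\medskip
\noindent{\bf Case I: rank two.} The building is a generalized $\ell$-gon, and $d_{jk}=\pi/\ell$. If $\ell=2$, the two vertices are independent and the correlation is zero. If $\ell\geq3$, the vertices of the two types have degrees $s+1$ and $t+1$, where $s,t\ge2$, and $s=t$ when $\ell=3$. The eigenvalue computation of Feit and Higman \cite{FH} gives
$$\corr(Y_j,Y_k)^2=\frac{s+t+2\sqrt{st}\,\cos(2\pi/\ell)}{(s+1)(t+1)} .$$
This is smaller than $\cos^2(\pi/\ell)$ exactly when
$$(\sqrt s-\sqrt t)^2\sin^2(\pi/\ell)<(\sqrt{st}-1)^2\cos^2(\pi/\ell).$$
For $\ell=3$ the left side is zero. For $\ell\ge4$ the inequality holds because $\sin(\pi/\ell)\le\cos(\pi/\ell)$ and $|\sqrt s-\sqrt t|<\sqrt{st}-1$.

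\medskip
\noindent{\bf Case II: rank at least three.} Choose a third type $l$. Let $\alpha_j,\alpha_k,\alpha_l$ be the angles of the spherical triangle spanned by the vertices of types $j,k,l$ of a chamber. The spherical law of cosines reads
\begin{equation}\label{eq cosines}
\cos d_{jk}=\frac{\cos\alpha_l+\cos\alpha_j\cos\alpha_k}{\sin\alpha_j\sin\alpha_k}.
\end{equation}

Let $\epsilon_j$ be the largest value of $\corr(Y_k,Y_l)$ conditioned on a value of $Y_j$, and define $\epsilon_k,\epsilon_l$ likewise. Given $Y_j$, the chamber is uniform in the link of $Y_j$. This link is a thick building of smaller rank, in which $d_{kl}=\alpha_j$. By induction, $\alpha_j\le\pi/2$ and $\epsilon_j\le\cos\alpha_j<1$, with $\epsilon_j<\cos\alpha_j$ if $\alpha_j<\pi/2$. The same holds for $k$ and $l$. In particular $d_{jk}\le\pi/2$.

In view of \eqref{eq cosines}, both the weak and the strict inequality will follow once we show that $\lambda=\corr(Y_j,Y_k)$ satisfies
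\begin{equation}\label{eq trickle}
\lambda\le\frac{\epsilon_l+\epsilon_j\epsilon_k}{\sqrt{1-\epsilon_j^2}\,\sqrt{1-\epsilon_k^2}} .
\end{equation}

We may assume $\lambda>0$. Choose functions $f$ of $Y_j$ and $g$ of $Y_k$, of mean zero and norm one, with $\E[fg]=\lambda$. By maximality, $\E[g\mid Y_j]=\lambda f$ and $\E[f\mid Y_k]=\lambda g$. If $\E[f\mid Y_l]=0$, then $\lambda\le\epsilon_l$ and \eqref{eq trickle} holds. Otherwise, let $h$ be $\E[f\mid Y_l]$ divided by its norm.

A function of one vertex that is also a function of another vertex takes equal values on adjacent chambers, so it is constant. Hence no two of $f,g,h$ are proportional, and they span a spherical triangle in $L^2$.

The angle of this triangle at $f$ is the angle between $g-\lambda f$ and $h-\E[hf]f$. The first vector equals $g-\E[g\mid Y_j]$, so it is orthogonal to all functions of $Y_j$. The inner product of the two vectors is therefore the expected covariance of $g$ and $h$ given $Y_j$. Its absolute value is at most
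$$\epsilon_j\,\big\|g-\E[g\mid Y_j]\big\|_2\,\big\|h-\E[h\mid Y_j]\big\|_2\le\epsilon_j\,\|g-\lambda f\|_2\,\big\|h-\E[hf]f\big\|_2 .$$
So the cosine of the angle at $f$ is at most $\epsilon_j$ in absolute value. The same argument gives the bound $\epsilon_k$ at $g$, because $\lambda g=\E[f\mid Y_k]$. It gives the bound $\epsilon_l$ at $h$, because $\E[fh]h=\E[f\mid Y_l]$.

The side joining $f$ and $g$ has cosine $\lambda$. The law of cosines for this triangle now yields \eqref{eq trickle}. \hfill$\square$

\end{document}
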